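# THE PRODUCT OF FACTORIAL SCHUR $P$-FUNCTIONS, AND GROMOV–WITTEN INVARIANTS OF THE ORTHOGONAL GRASSMANNIAN

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

The polynomials $P^*_\mu$, defined by A. Yu. Okounkov, were used by V. N. Ivanov [13] to count standard tableaux of skew shifted shape. If the integers $0,1,2,\dots$ in their definition are replaced by free parameters, they become the equivariant Schubert classes of the maximal orthogonal Grassmannian. A specialization gives the classes of the Lagrangian Grassmannian [11, 12]. In §1 we state a Littlewood–Richardson rule for these polynomials. It expresses every structure constant as a sum of products of positive roots, without cancellation. The rule is proved in §2.

As an application, we show in §3 that the same rule, started from another initial position, gives all structure constants of the equivariant quantum cohomology ring of the maximal orthogonal Grassmannian.

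For ordinary factorial Schur functions, a product rule was found by Molev and Sagan [21], and a positive one by Knutson and Tao [16]. Quantum versions were proved in [5, 4]. In the shifted case, positivity follows from the theorems of Graham [9] and Mihalcea [20]. To the best of our knowledge, positive rules were available only in special cases: for zero parameters and no quantum corrections [24], and for a factor with one row [19, 17]. The survey [22] discusses the equivariant problem. Our quantum rule appears to be new even when all parameters vanish. We do not treat $K$-theory or the quantum cohomology of the Lagrangian Grassmannian.

The proof moves the diagonal of a Schubert variety through closures of Borel orbits in the product of two Grassmannians. Such orbits were studied in [23, 1]. Computing structure constants by successive degenerations is an idea of Vakil [25], made equivariant by Knutson [15]. The order of our steps is modelled on the transition equations of [18, 10]. The local moves are those familiar from the Bruhat order on clans [26], and our use of eigenfunctions and slices follows Brion [2, 3].

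## §1. Formula for the product of two factorial Schur $P$-functions

The letters $\lambda,\mu,\nu,\kappa$ stand for strict partitions. We write $l(\lambda)$ for the number of parts and $|\lambda|$ for their sum. Let $y_1,y_2,\dots$ be independent parameters, and put $y_{-i}=-y_i$.

**Definition 1.1** ([13, 14]). For even $N\ge l=l(\lambda)$, put
$$
P_\lambda(x_1,\dots,x_N|y)=\frac1{(N-l)!}\sum_{w\in S(N)}w\Bigg[\prod_{i\le l}(x_i-y_1)\cdots(x_i-y_{\lambda_i})\prod_{i\le l,\ i<j\le N}\frac{x_i+x_j}{x_i-x_j}\Bigg],
$$
where $w$ permutes the variables $x$.

These polynomials do not change when two zero variables are appended. They define a basis of the algebra of supersymmetric functions with coefficients in $\mathbb Q[y]$. For $y=0$ we get Schur's $P$-functions, and for $y_k=k-1$ we get $P^*_\lambda$. Our aim is to compute the coefficients in
$$
P_\mu(x|y)\,P_\nu(x|y)=\sum_\lambda c^\lambda_{\mu\nu}\,P_\lambda(x|y).
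$$

Fix $n\ge2$ and consider only partitions whose parts are less than $n$. The numbers $-n,\dots,-1,1,\dots,n$ are called *positions*. Let $a(\lambda)$ be the set of positions that contains exactly one of $k,-k$ for each $k$, and whose positive elements are the numbers $\lambda_i+1$, together with $1$ if $l(\lambda)$ is odd. In this way we obtain every such set with an even number of positive elements. The number of two-element subsets of $a(\lambda)$ with positive sum is $|\lambda|$.

Given $\mu$ and $\nu$, we label each position:

- by $\bullet$ if it lies in both $a(\mu)$ and $a(\nu)$;
- by $\circ$ if it lies in neither;
- by the *sign* $+$ if it lies only in $a(\mu)$, and by the sign $-$ if it lies only in $a(\nu)$.

The *mirror* $i\mapsto-i$ exchanges $\bullet$ with $\circ$ and $+$ with $-$.

**Definition 1.2.** A *pattern of type* $(\mu,\nu)$ is this labelling together with a set of *arcs* $(i,j)$, $i<j$, satisfying the following conditions.

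1) The left end of an arc is a $\circ$ or $-\infty$, and the right end is a $\bullet$ or $+\infty$. At least one end is finite.

2) Every $\circ$ and every $\bullet$ is an end of exactly one arc.

3) If $(i,j)$ is an arc, then its mirror $(-j,-i)$ is an arc different from it.

An arc is *finite* if both its ends are finite. The arcs and the signs are called the *blocks* of the pattern. They determine the pattern.

A *crossing* of a pattern $D$ is a pair of positions $(i,j)$, $i\ne-j$, for which $D$ has arcs $(p,j)$ and $(i,q)$ with $p<i<j<q$. Crossings come in mirror pairs. Let $\operatorname{cr}D$ be the number of these pairs, and put
$$
\dim D=|\mu|+|\nu|-\operatorname{cr}D .
$$

We now define operations on patterns, with three conventions. Every operation is performed simultaneously on the mirror blocks. The finite positions involved must have distinct absolute values. An arc $(-\infty,+\infty)$, if it arises, is discarded.

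To *uncross* the crossing $(i,j)$ is to replace the arcs $(p,j),(i,q)$ by $(i,j),(p,q)$.

The *moves* applicable to a finite arc $(i,j)$ are the following.

- **(M1)** Replace the arc by opposite signs at $i$ and $j$, in either order.
- **(M2)** Take a sign $s$ at a position $k$ with $i<k<j$. Replace the arc and the sign either by the arc $(i,k)$ and the sign $s$ at $j$, or by the sign $s$ at $i$ and the arc $(k,j)$.
- **(M3)** Take opposite signs at positions $k,l$ with $i<k<l<j$. Replace the arc and both signs by the arcs $(i,k),(l,j)$.
- **(M4)** Take an arc $(k,l)$ with $i<k<l<j$. Replace the two arcs by $(i,l),(k,j)$.
- **(M5)** Take arcs $(p,u),(v,q)$ with $p<v<u<q$, one of which is $(i,j)$. Replace them by $(p,v),(u,q)$.

A move preserves the number of elements of $a(\mu)$, and of $a(\nu)$, among the positions involved. Hence it preserves the parity condition, and its result is again a pattern.

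**Definition 1.3.** Let $D$ be a pattern with crossings. Its *top crossing* $(i,j)$ is the one with the smallest $i$ and, for this $i$, the largest $j$. Let $D^+$ be the result of uncrossing it. A *step* from $D$ is one of the following:

a) the passage to $D^+$, with weight $y_j-y_i$;

b) the passage to the result of a move applied to the arc $(i,j)$ of $D^+$, provided that this result has dimension $\dim D$. The weight of such a step is $1$.

A *game* is a sequence of steps, possibly empty, that ends at a pattern without crossings. Its *weight* is the product of the weights of its steps. Its *type* is the type of its last pattern.

Let $D_\lambda$ be the pattern of type $(\lambda,\lambda)$ with no finite arcs. The following is our main theorem.

**Theorem 1.4.** *The coefficient $c^\lambda_{\mu\nu}$ is the sum of the weights of all games of type $(\mu,\nu)$ that start at $D_\lambda$.*

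Each factor $y_j-y_i$ is a positive root, that is, a nonnegative integer combination of $y_1+y_2,\ y_2-y_1,\ y_3-y_2,\dots$. Thus the rule is positive in the sense of [9]. Exchanging $+$ and $-$ shows directly that it is symmetric in $\mu$ and $\nu$. We shall see that every game has fewer than $n^4$ steps.

**Example 1.5.** Let $n=3$ and $\lambda=(2,1)$. The pattern $D_0=D_\lambda$ has labels $\circ\circ\bullet\circ\bullet\,\bullet$. Let $D_1$ and $D_2$ have the same labels and the finite arc $(-3,2)$, respectively $(-3,-1)$, with its mirror. Let $D_3$ have labels $\circ\bullet\circ\bullet\circ\,\bullet$ and the finite arc $(-3,1)$ with its mirror. Write $[\mu,\nu]$ for the pattern of type $(\mu,\nu)$ without crossings. The steps are
$$
\begin{aligned}
D_0&\to(y_2+y_3)D_1+D_3+[\varnothing,21]+[21,\varnothing],\\
D_1&\to(y_3-y_1)D_2+[2,2]+[1,21]+[21,1],\\
D_2&\to(y_2-y_1)[21,21]+[2,21]+[21,2],\\
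D_3&\to(y_3-y_2)[2,2]+[1,2]+[2,1].
\end{aligned}
$$
For instance, there are two games of type $(2,2)$, and $c^{21}_{2,2}=(y_2+y_3)+(y_3-y_2)=2y_3$.

**Remark 1.6.** The equivariant Schubert classes of the Lagrangian Grassmannian of $\mathbb C^{2n-2}$ are represented by $2^{l(\lambda)}P_\lambda(x|0,y_2,y_3,\dots)$, see [11]. Its structure constants are therefore
$$
2^{l(\mu)+l(\nu)-l(\lambda)}\,c^\lambda_{\mu\nu}\big|_{y_1=0},
$$
so Theorem 1.4 gives a positive rule for them as well.

For $y_k=k-1$ all weights are positive integers, and we obtain the multiplication table of the polynomials $P^*_\mu$. Let $g_{\kappa/\mu}$ denote the number of shifted standard tableaux of shape $\kappa/\mu$. By [13, Theorem 1.6], for $\kappa\supset\mu,\nu$ and these values of $y$,
$$
\frac{g_{\kappa/\mu}}{(|\kappa|-|\mu|)!}\cdot\frac{g_{\kappa/\nu}}{(|\kappa|-|\nu|)!}
=\frac{g_\kappa}{|\kappa|!}\sum_{\lambda\subset\kappa}c^\lambda_{\mu\nu}\,\frac{g_{\kappa/\lambda}}{(|\kappa|-|\lambda|)!}.
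$$

## §2. Proof of the formula for the product

Let $V$ be a complex vector space with a basis $e_i$ indexed by the positions, and with the symmetric form $(e_i,e_j)=\delta_{i,-j}$. Let $B\supset T$ be the upper triangular and diagonal subgroups of $SO(V)$. We denote the weight of $e_i$ by $-y_i$. A weight is identified with the equivariant class of the origin in the corresponding one-dimensional representation.

Let $L_\lambda$ be the span of the vectors $e_i$, $i\in a(\lambda)$. These subspaces are the $T$-fixed points of a component $X$ of the variety of maximal isotropic subspaces of $V$. Let $X_\lambda$ be the closure of the cell $BL_\lambda$. Define the Schubert classes $\sigma_\lambda\in H_T^*(X)$ by $\int_{X_\lambda}\sigma_\mu=\delta_{\lambda\mu}$.

We use the following theorem of Ikeda and Naruse [12]. *The value of $P_\lambda(x|y)$ at $x=(y_i)_{i\in a(\kappa),\,i>0}$ is zero unless $\lambda\subset\kappa$, and it equals the restriction of $\sigma_\lambda$ to the point $L_\kappa$.* (With our signs, $\sigma_{(1)}$ restricts to $y_1+y_2$ at $L_{(1)}$.)

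Restriction to the fixed points is injective, so $c^\lambda_{\mu\nu}=\int_{X_\lambda}\sigma_\mu\sigma_\nu$. In other words, if $\Delta:X\to X\times X$ is the diagonal embedding, then
$$
[\Delta(X_\lambda)]=\sum_{\mu,\nu}c^\lambda_{\mu\nu}\,[X_\mu\times X_\nu].\tag{2.1}
$$

Put $a=a(\mu)$ and $b=a(\nu)$. An affine chart of $X$ around $L_\mu$ consists of the subspaces with a basis
$$
e_v+\sum_{u\notin a}x_{uv}e_u\quad(v\in a),\qquad x_{uv}=-x_{-v,-u}.
$$
The cell $BL_\mu$ is given by the equations $x_{uv}=0$ for $u>v$, and it has dimension $|\mu|$. We denote points of $X\times X$ by $(L,L')$, and the analogous coordinates of $L'$ around $L_\nu$ by $x'_{uv}$.

For a pattern $D$ of type $(\mu,\nu)$, let $o_D$ be the point with $x=0$, with $x'_{uv}=\pm1$ for the finite arcs $(u,v)$, and with all other $x'_{uv}$ equal to zero. Its $B$-orbit $O_D$ does not depend on the choice of signs. We write $[D]$ for the equivariant class of the closure of $O_D$.

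**Proposition 2.1.** *Every $B$-orbit in $X\times X$ equals $O_D$ for exactly one pattern $D$.*

*Proof.* We may assume that $L=L_\mu$ and $L'\in BL_\nu$. For $u<v$, $u\notin b$, $v\in b$, the root subgroup of the pair $(u,v)$ translates the coordinate $x'_{uv}$. It fixes $L_\mu$ unless $u\notin a$ and $v\in a$. Hence we can make $x'_{uv}=0$ unless $u$ is a $\circ$ and $v$ is a $\bullet$.

The remaining coordinates form a skew-symmetric matrix $M_{jk}=x'_{-j,k}$ indexed by the positions labelled $\bullet$. The triangular group on these positions embeds in $B$ and fixes $L_\mu$ and $L_\nu$. It allows us to rescale rows and columns, and to add a multiple of a row and column to a later row and column.

Take the first nonzero row $j$ and its first nonzero entry $M_{jk}$. Using this entry we clear the rest of the rows and columns $j$ and $k$, and then we repeat. The result has at most one nonzero entry, equal to $\pm1$, in each row. It is a point $o_D$.

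For uniqueness, note that the labels are determined by the cells containing $L$ and $L'$. Let $F_j$ be the span of the $e_k$ with $k\le j$. Let $L_{ij}$ and $L'_{ij}$ be the images of $L\cap F_j$ and $L'\cap F_j$ in $F_j/F_{i-1}$. The numbers
$$
r(i,j)=\#\{\text{labels }\bullet\text{ in }[i,j]\}-\dim(L_{ij}\cap L'_{ij})\tag{2.2}
$$
are $B$-invariant. At $o_D$, the number $r(i,j)$ counts the finite arcs contained in $[i,j]$. So these numbers determine $D$. $\square$

For a block $A$, let $V_A$ be the span of the basis vectors at its finite positions, and let $\bar A$ be the mirror block. Let $T_D\subset T$ be the torus of elements that act on each $V_A$ by a scalar $z_A$. The only relations between these scalars are $z_{\bar A}=z_A^{-1}$, and $T_D$ fixes $o_D$.

Let $S_D$ be the affine subspace of the chart through $o_D$ along which the following coordinates vary:

- all $x_{uv}$ and $x'_{uv}$ with $u>v$;
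- the coordinates $x'_{uv}$ for the crossings $(u,v)$ of $D$.

**Proposition 2.2.** a) *The space $S_D$ is complementary to the tangent space of $O_D$ at $o_D$. In particular, $\dim O_D=\dim D$.*

b) *A one-parameter subgroup of $T_D$ contracts $S_D$ to $o_D$, and the action map $B\times S_D\to X\times X$ is smooth.*

*Proof.* a) We compare the weight spaces of $T_D$. The coordinates $x_{uv},x'_{uv}$ with $u\in A$, $v\in C$ have weight $z_A/z_C$. Every block has at most one position in $a$ and at most one outside $a$, and the same holds for $b$.

If $C=\bar A$, it follows that $u=-v$, so these coordinates vanish identically. If $C=A$, this block is a finite arc $(u,v)$. Both directions $x_{uv},x'_{uv}$ are then tangent to the orbit, as one sees from the action of $T$ and of the root subgroup of $(u,v)$.

Now let $C\ne A,\bar A$. The part of $\operatorname{Lie}B$ of weight $z_A/z_C$ is spanned by the matrices $E_{rs}-E_{-s,-r}$ with $r\in A$, $s\in C$, $r<s$. If one of the two blocks is a sign, there is at most one coordinate of this weight. Its direction is tangent to the orbit exactly when $u<v$.

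Suppose that $C=(p,v)$ and $A=(u,q)$ are arcs. There are no coordinates of this weight unless $u$ and $v$ are finite. In that case the pair $(r,s)=(u,v)$ moves $(x_{uv},x'_{uv})$ in the direction $(1,1)$. The pairs $(u,p),(q,v),(q,p)$ move it in the direction $(0,1)$. Only pairs with finite $r<s$ are available. So the tangent space meets this weight space in zero if $u>v$, in the line $(1,1)$ if $p<u<v<q$, and in the whole plane otherwise.

This proves that $S_D$ is a complement. Its dimension is the codimension of $BL_\mu\times BL_\nu$ plus $\operatorname{cr}D$, which gives the formula for $\dim O_D$.

b) Let $m_A$ be the sum of the two ends of $A$. Here we read $\pm\infty$ as $\pm(n+1)$, and for a sign at $k$ we put $m_A=2k$. Then $m_{\bar A}=-m_A$, and $m_A>m_C$ for every weight $z_A/z_C$ of $S_D$. Hence the subgroup $z_A=s^{m_A}$ contracts $S_D$ as $s\to0$. By a), the action map is smooth along $B\times\{o_D\}$. By the contraction, it is smooth everywhere. $\square$

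Next we find the orbits that meet the weight subspace $S_{AC}\subset S_D$ of weight $z_A/z_C$. A point of $S_{AC}$ differs from $o_D$ only in the summand $V_A\oplus V_C$ and in its mirror.

If $C=(p,v)$ and $A=(u,q)$ are arcs, then, up to signs of the basis vectors, the components of $L$ and $L'$ in $V_A\oplus V_C$ are
$$
\langle e_v+ce_u,\ e_q\rangle,\qquad\langle e_v+e_p+c'e_u,\ e_q+e_u\rangle.\tag{2.3}
$$
We omit $e_p$ if $p=-\infty$, and we omit the second vectors if $q=+\infty$. If $u<v$, then $c=0$.

If $C$ is a sign at $v$, we omit $e_p$ and keep the first vector only in $L$ (for $+$) or only in $L'$ (for $-$). If $A$ is a sign at $u$, the second vectors are replaced by the single vector $e_u$, in $L$ (for $+$) or in $L'$ (for $-$).

The pattern of a point of $S_{AC}$ other than $o_D$ is obtained from $D$ by replacing $C$, $A$ and their mirrors as follows.

| | Blocks $C$, $A$ of $D$ | Points | New blocks | Inverse operation |
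|---|---|---|---|---|
| 1 | opposite signs at $v<u$ | all | $(v,u)$ | M1 |
| 2 | sign $s$ at $v$, arc $(u,q)$, $v<u$ | all | $(v,q)$, $s$ at $u$ | M2 |
| 3 | arc $(p,v)$, sign $s$ at $u$, $v<u$ | all | $(p,u)$, $s$ at $v$ | M2 |
| 4 | $(p,v),(u,q)$, $p<u<v<q$ | all | $(u,v),(p,q)$ | M4 |
| 5 | $(p,v),(u,q)$, $v<u$ | $c=0$ | $(p,q)$, $+$ at $v$, $-$ at $u$ | M3 |
| 6 | the same | $c'=0$ | $(p,q)$, $-$ at $v$, $+$ at $u$ | M3 |
| 7 | the same | $c=c'$ | $(p,u),(v,q)$ | M5 |
| 8 | the same | all others | $(v,u),(p,q)$ | |

To check the table, note that the numbers (2.2) are additive over coordinate summands, so no arc joins different summands. The labels are read from the highest terms of the vectors in (2.3). The arcs are then determined by three observations.

- If $p$ is finite, the two components intersect trivially, so no new arc has an end at $-\infty$.
- If $q$ is finite, they span the summand, so no new arc has an end at $+\infty$.
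- In rows 4, 7 and 8, formula (2.2) shows that $u$ and $v$ are joined exactly when $c\ne c'$.

Row 4 shows that $O_D$ lies in the closure of the orbit of any pattern obtained from $D$ by uncrossing. Thus **uncrossing strictly increases the dimension**.

**Proposition 2.3.** *Let $(i,j)$ be a finite arc of a pattern $E$. Then*
$$
(y_j-y_i)[E]=\sum_{D}[D]-\sum_{D'}[D'].
$$
*Here $D$ runs over the patterns of dimension $\dim E-1$ that have the crossing $(i,j)$ and give $E$ when it is uncrossed. The second sum is over the moves applied to the arc $(i,j)$ of $E$ whose result $D'$ has dimension $\dim E-1$.*

*Proof.* Let $g\in B$ fix $o_E=(L,L')$. The condition $ge_j\in L$ gives $g_{ij}=0$, and then $g(e_j\pm e_i)\in L'$ gives $g_{ii}=g_{jj}$. Hence
$$
f(g\,o_E)=g_{ii}/g_{jj}\qquad(g\in B)
$$
is a well-defined invertible function on $O_E$. It satisfies $f(to)=t_{ii}t_{jj}^{-1}f(o)$ for $t\in T$ and $o\in O_E$. Regard $f$ as a rational function on the closure $Y$ of $O_E$. It is an equivariant rational section of the trivial line bundle of weight $y_j-y_i$, so
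$$
[\operatorname{div}f]=(y_j-y_i)[E].
$$

By Proposition 2.1, each component of this divisor is the closure of an orbit $O_D\subset Y$ with $\dim D=\dim E-1$. Fix such an orbit. By Proposition 2.2, the intersection $\Gamma=Y\cap S_D$ is a reduced curve, and $\Gamma\setminus\{o_D\}\subset O_E$. Divisors of rational functions commute with smooth pullback [8, §1.7]. Therefore the coefficient of $[D]$ is the sum of the orders of $f$ at $o_D$ along the components of $\Gamma$.

Every component of $\Gamma$ is stable under the connected torus $T_D$. So the weights of the coordinates that vary along it are proportional. The weights $z_A/z_C$ form part of a root system of type $D$, and they are all positive on the contracting subgroup. Hence proportional weights are equal, and the component is a line in a single space $S_{AC}$.

This line cannot belong to row 8, because $\Gamma$ would then contain a plane. So the components of $\Gamma$ are exactly the lines of rows 1–7 whose pattern is $E$.

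On such a line, $f$ is a constant multiple of the $m$th power of the coordinate, where
$$
t_{ii}/t_{jj}=(z_A/z_C)^m\qquad(t\in T_D).
$$
If $(i,j)$ is a block of $D$, then $m=0$. Otherwise, after passing to the mirror blocks if necessary, $(i,j)$ is one of the new arcs in the table. Each new arc has one end in $A$ and the other in $C$. We get $m=1$ if its left end is in $A$, and $m=-1$ if its left end is in $C$.

The case $m=1$ occurs only for the arc $(u,v)$ in row 4, and it gives the first sum. The cases with $m=-1$ are in bijection with the moves (M1)–(M5) applied to $(i,j)$, as the last column of the table shows. They give the second sum. $\square$

It remains to show that for a top crossing the first sum has a single term.

**Proposition 2.4.** *Let $(i,j)$ be the top crossing of $D$.*

a) *The crossings of $D^+$ are those of $D$ except $(i,j)$ and its mirror. In particular, $\dim D^+=\dim D+1$.*

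b) *If $D''\ne D$ has the crossing $(i,j)$ and gives $D^+$ when it is uncrossed, then $\dim D''<\dim D$.*

c) *Every sequence of steps has length less than $n^4$.*

*Proof.* For a position $v$ labelled $\bullet$, let $-\pi(v)$ be the left end of its arc. We call $\pi(v)$ the *partner* of $v$. It is either $+\infty$ or another $\bullet$, whose partner is then $v$.

A mirror pair of crossings $(-u,v),(-v,u)$ corresponds to a two-element set $\{u,v\}$ of $\bullet$'s with
$$
u+v>0,\qquad\pi(u)>v,\qquad\pi(v)>u.
$$
We call this set a crossing too. Uncrossing it makes $u$ the partner of $v$, and $\pi(u)$ the partner of $\pi(v)$. Order such sets by their larger element and then by their smaller element. The top crossing is the greatest one, $\{j,k\}$, where $k=-i>j$.

Put $j'=\pi(j)>k$ and $k'=\pi(k)>j$. Maximality of $\{j,k\}$ gives two facts.

- $(*)$ No $v$ satisfies $k<v<j'$ and $\pi(v)>j$. Otherwise $\{j,v\}$ would be a greater crossing.
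- $(**)$ No $v\ne k$ satisfies $j<v<k'$ and $\pi(v)>k$. Otherwise $\{v,k\}$ would be a greater crossing.

Taking $v=k'$ in $(*)$, we see that $k<k'<j'$ is impossible.

a) In $D^+$ the partners are $j\leftrightarrow k$ and $j'\leftrightarrow k'$. Let $v\notin\{j,k,j',k'\}$. The set $\{j,v\}$ or $\{k',v\}$ can be a crossing of just one of $D,D^+$ only if $v$ violates $(*)$. The same holds for $\{k,v\}$ and $\{j',v\}$, with $(**)$ in place of $(*)$.

Among the subsets of $\{j,k,j',k'\}$, only $\{j,k\}$ and $\{j,k'\}$ can be crossings of either pattern. The first is a crossing of $D$ and not of $D^+$. Apart from positivity of the sum, the condition for the second is $k'<j'$ in $D$ and $k'<k$ in $D^+$. These conditions are equivalent.

b) Let $x>k$ and $x'>j$ be the partners of $j$ and $k$ in $D''$. Then $(x,x')\ne(j',k')$. Either $x,x'$ are partners in $D^+$, or both are infinite. We show that $D$ is obtained from $D''$ by one or two uncrossings, which proves the claim.

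Suppose that $(x,x')=(k',j')$. Then $k'>k$, and so $j'<k'$. Thus $\{j,j'\}$ is a crossing of $D''$, and uncrossing it gives $D$.

Otherwise, those of $x,x'$ that are finite lie outside $\{j,k,j',k'\}$. By $(*)$ and $(**)$ we have $x\ge j'$ and $x'\ge k'$, with equality only for infinite values. In particular, at least one of $j',k'$ is finite. If $j'$ is finite, then $\{j,j'\}$ is a crossing of $D''$. Uncrossing it gives $j\leftrightarrow j'$ and $x\leftrightarrow k'$. If $k'$ is finite, we can then uncross $\{k,k'\}$, which gives $k\leftrightarrow k'$ and $x\leftrightarrow x'$. The result is $D$.

c) By a), the step to $D^+$ keeps the type and lowers the top crossing, or leaves no crossings.

A move other than (M4) changes the type. By the table, the new orbit lies in the closure of $O_{D^+}$. It therefore lies in the boundary of $BL_\mu\times BL_\nu$, and $|\mu|+|\nu|$ decreases.

The move (M4) takes partners $u<j$ and $v<k$ of each other in $D^+$, and produces $u\leftrightarrow k$ and $v\leftrightarrow j$. Only $u$ and $v$ receive larger partners. So every new crossing contains $u$ or $v$, and both of its elements are less than $k$. Again the top crossing is lowered.

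The number $|\mu|+|\nu|$ takes at most $n(n-1)+1$ values, and a given type has at most $\binom n2$ possible top crossings. The bound follows. $\square$

**Theorem 2.5.** *For every pattern $D$, the coefficient of $[X_\mu\times X_\nu]$ in $[D]$ is the sum of the weights of the games of type $(\mu,\nu)$ that start at $D$.*

*Proof.* If $D$ has type $(\mu,\nu)$ and no crossings, then $O_D$ is dense in $BL_\mu\times BL_\nu$ by Proposition 2.2. Hence $[D]=[X_\mu\times X_\nu]$.

Otherwise, apply Proposition 2.3 to $E=D^+$ and the top crossing $(i,j)$. By Proposition 2.4 a), b), the first sum consists of $[D]$ alone. Thus
$$
[D]=(y_j-y_i)[D^+]+\sum_{D'}[D'],
$$
and the terms on the right are exactly the steps from $D$ with their weights. By Proposition 2.4 c), we can conclude by induction. $\square$

*Proof of Theorem 1.4.* We have $o_{D_\lambda}=(L_\lambda,L_\lambda)$, so the closure of its orbit is $\Delta(X_\lambda)$. Compare Theorem 2.5 with (2.1). $\square$

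## §3. Formula for the Gromov–Witten invariants of the orthogonal Grassmannian

The equivariant quantum product on $X$ has the form
$$
\sigma_\mu\star\sigma_\nu=\sum_{d\ge0}\sum_\lambda N^{\lambda,d}_{\mu\nu}\,\mathbf q^{\,d}\,\sigma_\lambda .
$$
Here $N^{\lambda,d}_{\mu\nu}$ is the equivariant three-point Gromov–Witten invariant of genus zero and degree $d$ of the classes $\sigma_\mu,\sigma_\nu,[X_\lambda]$. For $d=0$ it equals $c^\lambda_{\mu\nu}$.

Suppose that $l(\lambda)\le n-2d$. Let $K$ be the set of the $2d$ smallest elements of $a(\lambda)$, and write $-K=\{k_1<\dots<k_{2d}\}$. Let $D_{\lambda,d}$ be the pattern without signs whose $\bullet$'s form the set $(a(\lambda)\setminus K)\cup(-K)$, and whose finite arcs are
$$
(-k_2,k_1),\ (-k_4,k_3),\ \dots,\ (-k_{2d},k_{2d-1})
$$
and their mirrors. The proof below shows that this is indeed a pattern. Note that $D_{\lambda,0}=D_\lambda$.

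**Theorem 3.1.** *If $l(\lambda)>n-2d$, then $N^{\lambda,d}_{\mu\nu}=0$. Otherwise $N^{\lambda,d}_{\mu\nu}$ is the sum of the weights of all games of type $(\mu,\nu)$ that start at $D_{\lambda,d}$.*

*Proof.* The case $d=0$ is Theorem 1.4. If $2d>n$, the space of three-pointed stable maps has dimension $\dim X+2(n-1)d>3\dim X$. Its class then pushes forward to zero in $X^3$, and the invariants vanish.

Let $1\le d\le n/2$. Let $W$ be the variety of isotropic subspaces $U\subset V$ of dimension $n-2d$. Put $Z=\{(U,L)\in W\times X:U\subset L\}$, with projections $\alpha:Z\to X$ and $\beta:Z\to W$. We use the theorem of Buch, Kresch and Tamvakis [6], in its equivariant form [7]:
$$
N^{\lambda,d}_{\mu\nu}=\int_W\beta_*\alpha^*\sigma_\mu\cdot\beta_*\alpha^*\sigma_\nu\cdot\beta_*\alpha^*[X_\lambda].\tag{3.1}
$$

For arbitrary $\lambda$, define $K$ as above, and let $U_0$ be the span of the $e_i$ with $i\in a(\lambda)\setminus K$. The stabilizer of $L_\lambda$ in $B$ acts on $L_\lambda$ as the full triangular group. Hence the $B$-orbit of $(U_0,L_\lambda)$ is dense in $\alpha^{-1}(X_\lambda)$.

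The stabilizer of $U_0$ in $B$ acts on $U_0^\perp/U_0$ as a Borel subgroup of its special orthogonal group. So the fibre of this orbit over $U_0$ is the Schubert cell of $L_\lambda/U_0$. Its dimension is the number of two-element subsets of $K$ with positive sum.

There are no such subsets exactly when $K$ has no positive elements, or when $1$ is its only positive element. By the definition of $a(\lambda)$, this is equivalent to $l(\lambda)\le n-2d$. If the condition fails, then $\beta_*\alpha^*[X_\lambda]=0$. If it holds, then $\beta_*\alpha^*[X_\lambda]$ is the class of the closure $W_0$ of $BU_0$.

In the latter case, consider the irreducible variety
$$
\widetilde W=\{(U,L,L')\in W_0\times X\times X:\ U\subset L\cap L'\}.
$$
By the projection formula, (3.1) equals the integral of $\sigma_\mu\otimes\sigma_\nu$ over $\widetilde W$.

The fibre of $\widetilde W$ over $U_0$ is the square of a maximal orthogonal Grassmannian of $U_0^\perp/U_0$. The set $K$ has even size, and any two elements of $-K$ have positive sum. So $-K$ indexes the open cell of this Grassmannian, and $D_{\lambda,d}$ is a pattern.

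The finite arcs of $D_{\lambda,d}$ make $k_1,k_2$ partners, $k_3,k_4$ partners, and so on. They have no crossings among themselves. By Proposition 2.2, applied to $U_0^\perp/U_0$, they describe the dense Borel orbit in the fibre. Therefore the $B$-orbit of $(U_0,o_{D_{\lambda,d}})$ is dense in $\widetilde W$.

On this orbit $U=L\cap L'$, so the projection to $X\times X$ maps $\widetilde W$ birationally onto the closure of $O_{D_{\lambda,d}}$. Hence $N^{\lambda,d}_{\mu\nu}$ is the coefficient of $[X_\mu\times X_\nu]$ in $[D_{\lambda,d}]$. It remains to apply Theorem 2.5. $\square$

**Corollary 3.2.** *Let $l(\lambda)\le n-2d$. The ordinary Gromov–Witten invariant $N^{\lambda,d}_{\mu\nu}\big|_{y=0}$ is the number of games of type $(\mu,\nu)$ that start at $D_{\lambda,d}$ and consist only of steps of kind* b).

**Example 3.3.** For $n=3$, the pattern $D_{\varnothing,1}$ is the pattern $D_1$ of Example 1.5. Hence
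$$
N^{\varnothing,1}_{2,2}=N^{\varnothing,1}_{1,21}=1,\qquad N^{\varnothing,1}_{2,21}=y_3-y_1 .
$$
This agrees with the equivariant quantum cohomology of $X\cong\mathbb P^3$.
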